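\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{\mathbf k}
\newcommand{\bK}{\mathbf K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sL}{\mathsf L}
\newcommand{\sV}{\mathsf V}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}
\newcommand{\sY}{\mathsf Y}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\title[Time-dependent potentials on arbitrary manifolds]{Recovery of a time-dependent potential for the wave equation on an arbitrary compact Riemannian manifold with boundary}
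\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a compact connected Riemannian manifold of dimension $d\ge2$ with nonempty boundary, and let $T>0$. We consider solutions of $\p_t^2u-\Delta_gu+q(t,x)u=0$ in $(0,T)\times M$ with zero initial displacement. We prove that $q\in L^\infty$ is determined by the map taking the Dirichlet data and the initial velocity to the Neumann data and the final displacement. No condition is imposed on the geometry or on $T$, whereas Kian and Oksanen required $(M,g)$ to be simple and $T$ to exceed its diameter. For all but countably many $T$, the Dirichlet and Neumann data may be restricted to any two open sets that cover $\p M$, and one of the two may be empty.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Formulation of the problem}
Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $d\ge2$ with $\p M\ne\emptyset$. We write $\Box_g=\p_t^2-\Delta_g$ and $\Sigma=(0,T)\times\p M$. For a complex valued $q\in L^\infty((0,T)\times M)$, consider
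\begin{equation}\label{ibvp}
(\Box_g+q)u=0\ \text{ in }(0,T)\times M,\qquad u|_\Sigma=f,\qquad u|_{t=0}=0,\qquad \p_tu|_{t=0}=v_1 .
\end{equation}
Given open sets $\Gamma_1,\Gamma_2\subset\p M$, we define
\[
B_q^{\Gamma_1,\Gamma_2}(f,v_1)=\big(\p_\nu u|_{(0,T)\times\Gamma_2},\,u|_{t=T}\big),\qquad f\in C_0^\infty((0,T)\times\Gamma_1),\quad v_1\in C_0^\infty(\operatorname{int}M),
\]
and we write $B_q$ when $\Gamma_1=\Gamma_2=\p M$. The inverse problem is to find $q$ from this operator. The Cauchy data sets $\mathcal C_q$, $\mathcal C(q,0)$ and $\mathcal C(q,0,T)$ of Kian and Oksanen \cite{KO} each determine $B_q$. Lateral data alone cannot determine $q$ everywhere, because waves travel at finite speed.

\subsection{Physical and mathematical motivations}
The potential describes a medium that changes while it is being probed. If the wave speed varies strongly, rays focus or become trapped, so one would like a theory that allows conjugate points and trapping. Low regularity matters too, since potentials obtained by linearizing a semilinear equation are often only bounded.

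The problem is also the hyperbolic counterpart of the Calder\'on problem for a potential on a known manifold. That problem was solved on cylinders over simple manifolds in \cite{DKSU}. Following the recent work \cite{OAI}, it has been solved for bounded potentials on every compact manifold with boundary \cite[Corollary 1.6]{CFKU}. We ask whether the geometric hypotheses can be removed for the wave equation as well.

\subsection{Previous literature}
In Euclidean space, time-dependent potentials were recovered from scattering data by Stefanov \cite{St89}, from full Cauchy data by Isakov \cite{Is}, and from partial Cauchy data by Kian \cite{Ki}.

The closest earlier work is \cite{KO}. There $(M,g)$ is simple, that is, simply connected with strictly convex boundary and no conjugate points. It is shown that $\mathcal C(q,0)$ determines $q\in L^\infty$, and that $\mathcal C(q,0,T)$ does so if $T>\operatorname{Diam}(M)$. A result with partial lateral data is obtained when $M$ lies in a conformal cylinder over a simple manifold. For later results on conformal cylinders see \cite{LSY,ZDJ}.

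The works \cite{FIKO,FIO} deduce injectivity of the light ray transform on $\R\times M$ from injectivity of the geodesic ray transform on $M$. The latter fails on some manifolds with boundary. It holds locally near strictly convex boundary points, see \cite{UV} for $d\ge3$ and \cite{TT} for $d\ge2$. For real analytic Lorentzian metrics, a support theorem for the light ray transform is due to Stefanov \cite{St17}. Other approaches to time-dependent coefficients use unique continuation under curvature bounds \cite{AFO}, or plane waves and weighted estimates \cite{KRS,ORS}. To our knowledge, none of these works covers bounded potentials on a general smooth manifold.

\subsection{Main results}

\begin{thm}\label{t1}
Let $T>0$ and $q_1,q_2\in L^\infty((0,T)\times M)$. If $B_{q_1}=B_{q_2}$, then $q_1=q_2$.
\end{thm}

This removes all hypotheses on the metric and on $T$ from \cite[Theorems 1.2 and 1.3]{KO}. The presence of a boundary is necessary. On a closed manifold, the potentials $q(t)$ and $q(T-t)$ give the same map $v_1\mapsto u|_{t=T}$, as one sees by expanding in eigenfunctions and using the constancy of the Wronskian.

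A \emph{broken geodesic} is a unit speed geodesic that is reflected specularly at $\p M$. We call $T$ \emph{exceptional} if the initial vectors of the $2T$-periodic broken geodesics form a set of positive measure in $SM$. Sets corresponding to different minimal periods are disjoint, so at most countably many $T$ are exceptional.

\begin{thm}\label{t2}
Suppose that $\Gamma_1\cup\Gamma_2=\p M$ and that $T>0$ is not exceptional. If $q_1,q_2\in L^\infty((0,T)\times M)$ and $B_{q_1}^{\Gamma_1,\Gamma_2}=B_{q_2}^{\Gamma_1,\Gamma_2}$, then $q_1=q_2$.
\end{thm}

One may take $\Gamma_2=\emptyset$, so that only the final displacement is measured, or $\Gamma_1=\emptyset$, so that the only input is the initial velocity. For nonexceptional $T$, and after the conformal reduction in \cite[Section 4]{KO}, the theorem extends \cite[Theorem 1.4]{KO} to all manifolds and all covers of the boundary. We do not know whether the exceptional times can be allowed, or whether one arbitrarily small set $\Gamma_1=\Gamma_2$ suffices.

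Both theorems follow from a result on the light ray transform. Let $\p_+SM$ be the set of inward pointing unit vectors at $\p M$. Let $\tau_+(x,\theta)\in(0,\infty]$ be the first positive time at which the geodesic $\gamma_{x,\theta}$ meets $\p M$.

\begin{thm}\label{t3}
Let $q\in L^\infty(\R\times M)$ vanish for $t\notin[0,T]$. If
\begin{equation}\label{lrt}
\int_0^{\tau_+(x,\theta)}q(t+s,\gamma_{x,\theta}(s))\,ds=0\qquad\text{for almost every }(t,x,\theta)\in\R\times\p_+SM,
\end{equation}
then $q=0$.
\end{thm}

\subsection{Remarks about the proofs of the main results}
We obtain \eqref{lrt} from Gaussian beams. They are made odd in time at $t=0$ and $t=T$, as is done for geometric optics solutions in \cite{KO}. Condition \eqref{lrt} yields a solution $w$ of $(\p_t+X)w=q$, where $X$ is the geodesic vector field, that vanishes outside $M$ and at late times. Although $M$ need not carry a convex function, the support of $w$ can always be touched from the future by a null or a strictly null-convex hypersurface.

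At a contact point we argue in two steps. First we show that $w$, smoothed in time, is analytic in the direction variable near a tangent light ray. Then we form the Borel transform of its Taylor series along a great circle. This is the Fourier transform of an analytic functional that solves a homogeneous transport equation. A Carleman estimate shows that the functional is a distribution on the real line, and the transport equation then forces it to vanish. Working on the frame bundle makes all curvature errors vertical, so that the metric need only be smooth.

Several tools are borrowed. Gaussian regularization in a variable in which the coefficients are analytic is Tataru's idea \cite{Ta}. The operators $\eta_\pm$ below are those of Guillemin and Kazhdan \cite{GK}. Carleman estimates for $X$ appear in \cite{PS}, and complexified directions in \cite{BP}. The second step plays the part that the microlocal Holmgren theorem \cite[Theorem 8.5.6]{Ho} plays in \cite{St17}.

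\subsection{Outline}
Section 2 derives \eqref{lrt} from the data, and Section 3 collects identities on the frame bundle. Analyticity in the direction variable is proved in Section 4. Sections 5 and 6 contain the Carleman estimate and the unique continuation argument. The theorems are proved in Section 7.

\section{Reduction to the light ray transform}

We assume the hypotheses of Theorem \ref{t1} or of Theorem \ref{t2}, and extend $q=q_2-q_1$ by zero. We use the following result of \cite{LLT}. For a source in $L^2$, Dirichlet data in $H^1(\Sigma)$ and compatible initial data of finite energy, the wave equation has a unique solution of finite energy, with $\p_\nu u\in L^2(\Sigma)$, depending continuously on the data.

Let $u_2$ solve \eqref{ibvp} with the potential $q_2$ and with inputs as in the definition of $B_{q_2}^{\Gamma_1,\Gamma_2}$. Let $u_1$ solve $(\Box_g+q_1)u_1=0$ with $u_1|_{t=T}=0$, $\p_tu_1|_{t=T}\in C_0^\infty(\operatorname{int}M)$ and $u_1|_\Sigma\in C_0^\infty((0,T)\times\Gamma_2)$. Then
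\begin{equation}\label{id}
\int_0^T\!\!\int_Mq\,u_1u_2\,dV_g\,dt=0 .
\end{equation}
Indeed, subtract $u_2$ from the solution for $q_1$ with the same inputs. The difference $u$ satisfies $(\Box_g+q_1)u=qu_2$ with zero initial and Dirichlet data. Moreover $u|_{t=T}=0$, and $\p_\nu u=0$ on $(0,T)\times\Gamma_2$. Green's formula for $u$ and $u_1$ gives \eqref{id}.

\subsection{Gaussian beams}
Call a broken geodesic \emph{regular} if it is defined on $\R$, its reflections are transversal and locally finite, and none occurs at a time in $T\mathbb Z$. Almost every initial vector gives a regular broken geodesic \cite[Chapter 6]{CFS}.

Let $\gamma$ be regular. Split $[-T,2T]$ into consecutive intervals $I_l$ at the reflection times, and let $\gamma_l$ be $\gamma|_{I_l}$, continued slightly in an extension of $M$. The Gaussian beam construction \cite{Ra}, \cite[Chapter 2]{KKL} gives, for $\tau\ge1$, functions $U_l=\tau^{d/4}e^{i\tau\Theta_l}A_l$ on $[-T,2T]\times M$. They are supported in a small neighborhood of the graph of $\gamma|_{I_l}$, the amplitudes $A_l$ are bounded in $C^\infty$, and as $\tau\to\infty$:
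\begin{itemize}
\item[(a)] $\Box_gU_l\to0$ in $L^2$, and the boundary trace of $U_l+U_{l+1}$ tends to zero in $H^1$ near the reflection between $I_l$ and $I_{l+1}$;
\item[(b)] $\im\Theta_l\ge c\dist(x,\gamma_l(t))^2$, and $\p_t\Theta_l=1$ on the graph of $\gamma_l$;
\item[(c)] $\int_0^T\int_M h|U_l|^2\,dV_g\,dt\to\int_{I_l\cap[0,T]}h(t,\gamma(t))\,dt$ for every continuous $h$.
\end{itemize}
The construction is smooth and locally uniform in the initial vector of $\gamma$.

\subsection{Vanishing of the light ray transform}

\begin{prop}\label{red}
The function $q=q_2-q_1$ satisfies \eqref{lrt}.
\end{prop}

\begin{proof}
Fix a regular $\gamma$ and an interval $I_{l_0}$ that meets $(0,T)$. Let $\mathcal U_2$ be the sum of the $U_l$ over those intervals that can be reached from $I_{l_0}$ within $[-T,T]$ without passing a reflection in $\Gamma_1$. Define $\mathcal U_1$ in the same way, using $[0,2T]$ and $\Gamma_2$. Since $\Gamma_1\cup\Gamma_2=\p M$, the only term common to both sums is $U_{l_0}$. On $(0,T)\times M$ put
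\[
\tilde u_2(t)=\mathcal U_2(t)-\mathcal U_2(-t),\qquad \tilde u_1(t)=\overline{\mathcal U_1(t)}-\overline{\mathcal U_1(2T-t)} .
\]
By (a), these functions have the traces required in \eqref{id}, up to errors tending to zero in $H^1(\Sigma)$. The functions $(\Box_g+q_j)\tilde u_j$ tend to zero weakly in $L^2$, and the map from sources to solutions is compact on $L^2$. Hence the $\tilde u_j$ differ by $o(1)$ in $L^2$ from solutions to which \eqref{id} applies. Therefore $\int q\tilde u_1\tilde u_2\to0$.

We next expand $\tilde u_1\tilde u_2$ and test against a continuous function. The term $|U_{l_0}|^2$ has the limit in (c). Terms with exactly one time-reversed factor tend to zero, because the time derivative of their phase is close to $\pm2$. In the other terms without time reversal, the two curves meet at isolated times at most, so these terms tend to zero by (b).

The same holds for terms with two time-reversed factors, unless $\gamma_l(-t)=\gamma_{l'}(2T-t)$ on an interval for two of the pieces used. In that case we call $\gamma$ bad. A bad $\gamma$ is $2T$-periodic, so in Theorem \ref{t2} the bad curves form a null set. In Theorem \ref{t1} both sums consist of $U_{l_0}$ alone. A bad $\gamma$ is then a closed geodesic that never meets $\p M$, and such curves do not occur in \eqref{lrt}.

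As $\Gamma_1$ and $\Gamma_2$ are open, the same index sets can be used for all nearby broken geodesics. Let $m$ be a bounded measurable function of their initial vector that vanishes on the bad ones, and put $F_\tau=\int m\,\tilde u_1\tilde u_2\,d\gamma$. By dominated convergence, $\int qF_\tau\to0$, and for continuous $h$,
\[
\int hF_\tau\,dV_g\,dt\longrightarrow\int m(\gamma)\int_{I_{l_0}\cap[0,T]}h(t,\gamma(t))\,dt\,d\gamma .
\]
The maps $\gamma\mapsto\gamma_l(t)$ are submersions, so (b) shows that $F_\tau$ is bounded in $L^\infty$. The limit therefore holds for all $h\in L^1$, and in particular for $h=q$. Thus $q$ integrates to zero over every piece of almost every broken geodesic that meets $\p M$. This is \eqref{lrt}.
\end{proof}

\section{The transport equation on the frame bundle}

In Sections 3--6, $(N,g)$ is a closed Riemannian manifold of dimension $d\ge2$. The functions $w$ on $\R\times SN$ and $q$ on $\R\times N$ are real, they and all their $t$-derivatives are bounded, and
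\begin{equation}\label{tr}
(\p_t+X)w=q .
\end{equation}
Convolutions are taken in time. They preserve \eqref{tr}.

Let $\mathcal F$ be the bundle of orthonormal frames $F=(x,e_1,\dots,e_d)$. Let $H_j$ generate parallel transport in the direction $e_j$, and let $V_{jk}$ generate the rotation that turns $e_j$ towards $e_k$. These vector fields preserve the natural volume on $\mathcal F$. With $V=V_{12}$ we have
\begin{equation}\label{comm}
[V,H_1]=H_2,\qquad [V,H_2]=-H_1,\qquad [H_1,H_2]=\sum_{j<k}r_{jk}V_{jk},
\end{equation}
where the $r_{jk}$ are smooth and $r_{12}$ is the sectional curvature of the plane $e_1\wedge e_2$. We regard $w(t,x,e_1)$ as a function on $\R\times\mathcal F$ and set
\[
L=\p_t+H_1,\qquad \underline L=\p_t-H_1 .
\]
The function $W(\alpha)=w(t,x,e_1\cos\alpha+e_2\sin\alpha)$ satisfies, for $j,k\ge3$,
\begin{equation}\label{Weq}
\begin{gathered}
(\p_t+\cos\alpha\,H_1+\sin\alpha\,H_2)W=q,\qquad (V-\p_\alpha)W=0,\\
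(\sin\alpha\,V_{1j}-\cos\alpha\,V_{2j})W=0,\qquad V_{jk}W=0 .
\end{gathered}
\end{equation}
It is smooth in $\alpha$ with values in distributions. Let $\sum W_mz^m$ be its formal Taylor series in $z=\tan(\alpha/2)$. Then $W_0=w$, $W_1=2Vw$ and $LW_1+2H_2W_0=0$. For $m\ge1$ and $j\ge3$, \eqref{Weq} gives
\begin{equation}\label{rec}
\begin{gathered}
LW_{m+2}+2H_2W_{m+1}+\underline LW_m=0,\qquad 2V_{1j}W_{m+1}=V_{2j}(W_{m+2}-W_m),\\
2VW_m=(m+1)W_{m+1}+(m-1)W_{m-1}.
\end{gathered}
\end{equation}
Note that $q$ does not appear in \eqref{rec}.

\section{Analyticity in the direction variable}

Let $\gamma:[t_-,t_+]\to N$ be a unit speed geodesic. If $d=2$, let $K(t)$ be the Gauss curvature at $\gamma(t)$. If $d\ge3$, let $K$ be the constant $\sum_{j<k}\sup|r_{jk}|$. A \emph{tube} is the union of the curves $(t,\tilde\gamma(t),\dot{\tilde\gamma}(t))$, $t_-\le t\le t_+$, over all geodesics $\tilde\gamma$ in a neighborhood of $\gamma$. We identify a tube with its preimage in $\R\times\mathcal F$.

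\begin{prop}\label{an}
Suppose that $(t_\pm,\gamma(t_\pm),\dot\gamma(t_\pm))\notin\supp w$, and that there is a smooth function $J$ with
\begin{equation}\label{jac}
J>0,\qquad J''+KJ<0\qquad\text{on }[t_-,t_+].
\end{equation}
Then there are a tube $\mathcal T$ and $\eps_0>0$ such that, for each $\varphi\in C_0^\infty(-\eps_0,\eps_0)$ and some $C$,
\begin{equation}\label{anb}
\|\varphi*W_m\|_{L^2(\mathcal T)}+\|Z(\varphi*W_m)\|_{L^2(\mathcal T)}\le C^{m+1},\qquad m\ge0,\quad Z\in\{\p_t,H_1,H_2,V_{jk}\}.
\end{equation}
\end{prop}

We start from a tube near whose ends $w$ vanishes. It will be shrunk a fixed finite number of times, and $\eps_0$ is small compared with the margins. We put $a=-J'/J$, so that $a'-a^2>K$.

\subsection{Qualitative regularity}
By \eqref{jac} and Sturm comparison, the geodesics of a thin tube have no conjugate points. We use the following result from \cite[Section 3]{LOSU}. Suppose that a distribution vanishes near the ends of a null geodesic segment without conjugate points, and that its integrals over all nearby null geodesics vanish. Then its wave front set contains no spacelike covector conormal to the segment.

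By \eqref{tr} this applies to $q$. Since $q$ is smooth in $t$, all covectors in its wave front set are spacelike. Hence, in the tube, the wave front set of $q$ does not meet the characteristic set of $\p_t+X$. By propagation of singularities from the ends of the tube, the same holds for $w$ and its derivatives. Such a derivative $w'$ therefore lies in $H^1_{\rm loc}$ as soon as $(\p_t+X)w'\in L^2_{\rm loc}$. Commuting \eqref{tr} with vertical vector fields, we find by induction that all derivatives of $w$ in $t$ and in the direction variable are in $H^1_{\rm loc}$ in the tube. By density, this justifies the integrations by parts below.

\subsection{Estimates for the vertical derivatives}
Let $\chi\ge0$ be a smooth function of $(t,x,e_1)$, supported in a thin tube and equal to $1$ on a smaller one, with $L\chi=0$. Put $\varrho=\chi/J$ and
\[
f_n=\frac1{n!}\prod_{k=1}^n(V-ik)\,w,\qquad
E_n(w)=\|\varrho^nf_n\|+\frac1n\Big(\|\varrho^nLf_n\|+\sum_Z\|\varrho^nZf_{n-1}\|\Big),
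\]
where $Z$ runs over $H_2$ and the $V_{jk}$. Unmarked norms are $L^2$ norms. We have $Vf_n=(n+1)(f_{n+1}+if_n)$, and the Taylor series of $W$ is
\begin{equation}\label{gen}
e^{i\alpha}\sum_{n\ge0} f_n\,(i-ie^{i\alpha})^n .
\end{equation}

\begin{lem}\label{ind}
There are $C$ and $n_0$, depending only on $g$, $\chi$ and $J$, such that
\begin{equation}\label{Erec}
E_{n+2}(w)\le C\big(E_{n+1}(w)+E_n(w)+n^{-1}\|\varrho^n\p_tf_n\|\big),\qquad n\ge n_0 .
\end{equation}
\end{lem}

\begin{proof}
The operators $\eta_\pm=\frac12(H_1\mp iH_2)$ satisfy $V\eta_\pm=\eta_\pm(V\pm i)$. Applying $\prod_{k=0}^{n+1}(V-ik)$ to $(\p_t+\eta_++\eta_-)w=q$, we obtain
\begin{equation}\label{Qn}
\Big(LV^2+(n+2)H_2V-i(n+1)LV-\tfrac12(n+1)(n+2)(H_1+iH_2)\Big)f_n=0 .
\end{equation}
Let $h=1/(n+2)$ and $u=\varrho^{n+2}f_n$. Write $\sL,\sV,\sH,\sT$ for $hL,hV,hH_2,h\p_t$, and $\sV'$ for any of the other operators $hV_{jk}$. Put $\sY=\sH-a\sV$. Let $\cN'$ be the sum of the norms $\|\mathsf Mu\|$ over
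\[
\mathsf M\in\{\chi^{-1}\sV,\ \chi^{-1}\sV',\ \chi^{-1}\sH,\ \chi^{-1}\sL\sV,\ \chi^{-2},\ \chi^{-2}\sL,\ \sT\},
\]
and let $\cN=\cN'+\|\sV^2u\|+\|\sL\sV^2u\|+\|\sY\sV u\|+\sum\|\sV'\sV u\|$. Then $E_{n+2}\le C\cN$, and $\cN'$ is bounded by the right side of \eqref{Erec}. It suffices to show $\cN\le C\cN'$.

We first bound $\sV'\sV u$. Let $j\ge3$. Along the orbits of $V_{2j}$, the weight $\varrho$ is constant and $V^lw$ is a trigonometric polynomial of degree at most $l$. So $hV_{2j}$ has norm at most $1$ on the functions that occur here. Since $V_{2j}w=0$, equation \eqref{Qn} also holds with $(\p_t,H_1,H_2)$ replaced by $(0,V_{2j},[V,V_{2j}])$, and $[V,V_{2j}]=\pm V_{1j}$. It follows that
\begin{equation}\label{Vp}
\|hV_{1j}\sV u\|\le\|\sV^2u\|+C\cN',\qquad \|hV_{2j}\sV u\|\le C\cN'.
\end{equation}
The remaining $V_{jk}$ annihilate $\sV u$.

Conjugating \eqref{Qn} by $\varrho^{n+2}$ gives $\cQ u=0$, where $\cQ=\sL\sV^2+\sY\sV+\cQ'$ and $\cQ'$ is a combination of the operators $\mathsf M$ with smooth coefficients. Thus
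\begin{equation}\label{sq}
0=\|\cQ^*u\|^2+([\cQ^*,\cQ]u,u).
\end{equation}
To estimate the commutator, give weight $0$ to $\sL$ and to smooth functions, weight $1$ to $\sV,\sV',\sH,\chi^{-1}$, and weight $2$ to $\sT$. By \eqref{comm} and $L\chi=0$, each commutation gains a factor $h$ and does not increase the weight. So $h^{-1}[\cQ^*,\cQ]$ is a sum of monomials of weight at most $4$. Each monomial contains either at most two of the letters $\sL,\sH,\sT$ and no $\sV'$, or one $\sV'$ and none of $\sL,\sH,\sT$.

After reordering, such a monomial splits into two factors of weight at most $2$, each with at most one of these four letters. It therefore contributes $O(\cN^2)$. It contributes $O(\cN\cN')$ if it contains $\chi^{-1}$ or $\sT$, or has weight less than $4$. This is the case for all terms that involve $\cQ'$.

In particular $\|\cQ^*u\|\le C\sqrt h\,\cN$. Up to terms of the type $\cQ'$ and terms with a factor $h$, we have $\cQ^*=-\sL\sV^2+\sY\sV$. Hence
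\begin{equation}\label{LY}
\|\sL\sV^2u\|+\|\sY\sV u\|\le C(\cN'+\sqrt h\,\cN).
\end{equation}
The leading part of the commutator is $-2[\sL\sV^2,\sY\sV]$. With $\mathsf R=h[H_1,H_2]$, and up to terms with a factor $h$,
\[
-h^{-1}[\sL\sV^2,\sY\sV]=\big((a'-a^2)\sV-\mathsf R\big)\sV^3-a\sY\sV^3+\sY\sH\sV^2-2\sL(\sT-\sL)\sV^2 .
\]
By $a'-a^2>K$ and \eqref{Vp}, the first term contributes at least $c\|\sV^2u\|^2-C\cN(\cN'+h\cN)$ if the tube is thin. By \eqref{LY}, the others contribute $O(\cN(\cN'+\sqrt h\,\cN))$. Combining \eqref{Vp}--\eqref{LY} gives $\cN^2\le C\cN(\cN'+\sqrt h\,\cN)$, and the lemma follows.
\end{proof}

Let $\lambda\ge4$ be an integer. We call $\psi\in C_0^\infty(-2\eps_0,2\eps_0)$ a \emph{$\lambda$-kernel of size $A$} if $\|\psi^{(l)}\|_{L^1}\le A(C\lambda)^l$ for $l\le\lambda$, with $C$ independent of $\lambda$. Lemma \ref{ind} applies to each $\psi^{(l)}*w$, and induction on $n$ gives
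\[
E_n(\psi^{(l)}*w)\le A\,C_1^n(C\lambda)^l\sum_{k\le n/2}\frac{(C\lambda)^k}{k!},\qquad l+n/2\le\lambda .
\]
Consequently, for small $r>0$,
\begin{equation}\label{blur}
r^nE_n(\psi^{(l)}*w)\le CA\lambda^l\,2^{-n}e^{C_2\lambda r^2},\qquad l=0,1,\quad n\le\lambda+1 .
\end{equation}
It remains to remove the factor $e^{C_2\lambda r^2}$.

\subsection{High time frequencies}
Choose $\zeta_\lambda\in C_0^\infty(-\eps_0,\eps_0)$, equal to $1$ for $|t|\le\eps_0/2$, with $|\zeta_\lambda^{(l)}|\le(C\lambda)^l$ for $l\le\lambda+1$ \cite[Section 1.4]{Ho}. For $|\omega|\le4\lambda$, the function $\psi_{\lambda,\omega}=\zeta_\lambda(t)e^{i\omega t-\lambda t^2}$ is a $\lambda$-kernel of bounded size.

\begin{lem}\label{band}
On a smaller tube,
\[
\int_{\lambda/2\le|\omega|\le3\lambda}\|\psi_{\lambda,\omega}*f_n\|\,d\omega\le\lambda^CC^{n+1},\qquad n\le\lambda .
\]
\end{lem}

\begin{proof}
We treat $\lambda/4<\omega<4\lambda$. For negative $\omega$, change the sign of $\kappa$ below. Let $U(\alpha)$ be the sum \eqref{gen} for $\psi_{\lambda,\omega}*w$, truncated at $n=\lambda$. For small complex $\alpha$, \eqref{blur} gives $\|U(\alpha)\|\le Ce^{C_3\lambda|\alpha|^2}$. The truncation affects \eqref{Weq} only through the last two coefficients. By \eqref{blur}, $U$ thus satisfies \eqref{Weq} with right sides that are bounded in $L^2$.

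For $\alpha=iy$ with $y$ real, this means that the operators
\begin{equation}\label{CR}
\mathcal L=\p_t+\cosh y\,H_1+i\sinh y\,H_2,\quad V+i\p_y,\quad \tanh y\,V_{1j}+iV_{2j},\quad \p_t-2i\lambda\p_\omega-i\omega
\end{equation}
annihilate $U$ up to errors $O(\lambda^C)$ in $L^2$ of the variables $(t,F,y,\omega)$. For the last operator we use that $\zeta_\lambda'e^{i\omega t-\lambda t^2}$ is a $\lambda$-kernel of size $Ce^{-c\lambda}$. On the set $|yJ|<y_0$ put
\[
\Psi=\lambda y^2J^2\big(\beta_1(t,x,e_1)+\beta_2(y^2J^2/y_0^2)+\beta_3(\omega/\lambda)\big).
\]
Here the $\beta_j\ge0$ are smooth and independent of $\lambda$ and $y_0$, $L\beta_1=0$, and $\beta_2$ is nondecreasing. They vanish on a smaller tube, on $[0,1/4]$ and on $[1/2,3]$, respectively. They exceed $C_3/\min J^2$ near the lateral boundary of the tube, near $1$, and near $1/4$ and $4$, respectively. Let $u=\zeta e^{-\Psi}U$, where $\zeta$ cuts off in these boundary regions. There $e^{-\Psi}U$ has polynomially bounded norm.

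In the following we omit errors $O(\lambda^C(1+\|u\|)+\|u\|^2)$, and we write $\langle Z\rangle=\im(Zu,u)$. Let $Z_1,Z_2$ be real vector fields with bounded divergence such that $Z_1+iZ_2$ annihilates $U$ in the above sense. Then
\begin{equation}\label{two}
\langle Z_1\rangle=-\int(Z_2\Psi)|u|^2,\qquad \langle[Z_1,Z_2]\rangle\le\int(Z_1^2\Psi+Z_2^2\Psi)|u|^2 .
\end{equation}
The first relation follows by pairing the conjugated equation with $u$. The second follows by splitting the conjugated operator into its symmetric and skew parts and expanding the square.

For small $\kappa>0$, apply the second relation to $\mathcal L+y(\kappa-ia)(V+i\p_y)$, for which
\[
Z_1=\p_t+\cosh y\,H_1+\kappa yV+ay\p_y,\qquad Z_2=\sinh y\,H_2+\kappa y\p_y-ayV .
\]
Since $Z_1(yJ)=0$ and $L\beta_1=0$, we have $Z_1^2\Psi+Z_2^2\Psi=O(\kappa^2\lambda y^2+\lambda|y|^3)$, uniformly in $y_0$. By \eqref{comm},
\[
[Z_1,Z_2]=-2\kappa y\sinh y\,H_1+2ay\cosh y\,H_2+\sinh y\cosh y\,[H_1,H_2]-(\kappa^2+a'+a^2)yV .
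\]
We evaluate these terms by the first relation in \eqref{two}, applied to multiples of the operators \eqref{CR}. Up to $O(\lambda|y|^3)$, the factors multiplying $|u|^2$ are as follows:
\begin{itemize}
\item $yV$ gives $-y\Psi_y$, and $yH_2$ gives $L\Psi=-ay\Psi_y$;
\item $yV_{1j}$ and $yV_{2j}$ give zero, because $V_{2j}\Psi=0$;
\item $-y^2H_1$ gives the same as $y^2\p_t$, which gives $\omega y^2$ by the last operator in \eqref{CR}.
\end{itemize}
Therefore
\[
\int\Big(2\kappa\omega y^2+(a'-a^2-r_{12}+\kappa^2)\,y\Psi_y-C\kappa^2\lambda y^2-C\lambda|y|^3\Big)|u|^2\le C\|u\|^2+\lambda^C .
\]
The second term in the integrand is nonnegative. Taking first $\kappa$ and then $y_0$ small, we get $\lambda\|yu\|^2\le C_4\|u\|^2+\lambda^C$. On the set $\lambda y^2\le2C_4$ the norm of $U$ is already polynomially bounded. Hence $\|u\|\le\lambda^C$.

This bounds $U(iy)$ where $\Psi=0$. The equation $(V-\p_\alpha)U=O(1)$ transfers the bound to a fixed complex disc in $\alpha$, on a smaller tube. Cauchy's estimates finish the proof.
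\end{proof}

\begin{proof}[Proof of Proposition \ref{an}]
Put
\[
\psi_\lambda=\frac1{2\pi}\int_{-\lambda}^\lambda\psi_{\lambda,\omega}\,d\omega,\qquad \pi_\lambda=\psi_{2\lambda}-\psi_\lambda,\qquad \tilde\pi_\lambda=\frac1{2\pi}\int_{\lambda/2\le|\omega|\le3\lambda}\psi_{\lambda,\omega}\,d\omega .
\]
If the cutoffs $\zeta_\lambda$ are omitted, the Fourier transforms of $\psi_\lambda$ and $\tilde\pi_\lambda$ are the indicator functions of the ranges of integration, convolved with a Gaussian of variance $2\lambda$. The cutoffs change the $l$-th derivatives by $O(e^{-c\lambda}(C\lambda)^l)$ for $l\le\lambda$. It follows that $\psi_\lambda$ tends to the Dirac mass, that $\|\pi_\lambda*\varphi\|_{L^1}=O(\lambda^{-\infty})$, and that $\pi_\lambda-\pi_\lambda*\tilde\pi_\lambda$ is a $\lambda$-kernel of size $Ce^{-c\lambda}$.

For $n\ge4$ write
\[
\varphi*f_n=\varphi*\psi_n*f_n+\sum_{\lambda=n,2n,4n,\dots}\Big((\varphi*\pi_\lambda)*\tilde\pi_\lambda*f_n+\varphi*(\pi_\lambda-\pi_\lambda*\tilde\pi_\lambda)*f_n\Big).
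\]
The terms with $\tilde\pi_\lambda*f_n$ are estimated by Lemma \ref{band}. The others are estimated by \eqref{blur} with $C_2r^2\le c/2$. Thus $\|\varphi*f_n\|\le C^{n+1}$ on a tube, and the same holds for $\varphi'$. Lemma \ref{ind}, with $\chi$ supported in this tube, now gives $E_n(\varphi*w)\le C^{n+1}$. Changing variables in \eqref{gen} yields \eqref{anb}.
\end{proof}

\section{Carleman estimate}

This section and the next prove the following unique continuation result.

\begin{prop}\label{uc}
Let $\mathcal B\subset\mathcal F$ be open, let $f$ be real and smooth near $\overline{\mathcal B}$, and put $\sigma=t-f$. Suppose that $\sigma\le0$ on $\supp w\cap(\R\times\overline{\mathcal B})$, and let $\mathcal K$ be the part of this set where $\sigma=0$. Assume that $\mathcal K\subset\R\times\mathcal B$, that
\begin{equation}\label{null}
L\sigma=H_2\sigma=0\quad\text{on }\mathcal K,
\end{equation}
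and that the bounds \eqref{anb} hold on a neighborhood of $\mathcal K$. Then $\mathcal K$ is empty.
\end{prop}

\subsection{The Borel transform}
Fix a real Gevrey function $\varphi\in C_0^\infty(-\eps_0,\eps_0)$ with $\max\supp\varphi=0$ and $|\hat\varphi(\xi)|\le Ce^{-|\xi|^{0.9}}$. The set $\supp w\cap\{\sigma\ge-2\delta_0\}$ shrinks to $\mathcal K$ as $\delta_0\to0$. Fix a small $\delta_0$, and a cutoff $\chi_0(\sigma)$ equal to $1$ for $\sigma\ge-\delta_0$ and to $0$ for $\sigma\le-2\delta_0$. On $\R\times\mathcal B$ define
\[
k_n(v)=\varphi*\Big(\chi_0\sum_{m\ge0}\frac{(iv)^m}{m!}\,\varphi*W_{m+n}\Big),\qquad n\ge1 .
\]
These functions vanish for $\sigma>0$. Write $|k|_1^2=|k|^2+|\p_tk|^2+|H_1k|^2+|H_2k|^2$. By \eqref{anb}, there is $R\ge1$ such that
\begin{equation}\label{type}
\big\||k_n(v)|_1\big\|+\|V_{jk}k_n(v)\|\le C(R/2)^ne^{R|v|},\qquad v\in\mathbb C .
\end{equation}
Let $\bk=(R^{-n}k_n)_{n\ge1}$, a function with values in $\ell^2$, and let $D=-i\p_v$. Since $Dk_n=k_{n+1}$, the operator $D$ acts on $\bk$ as a shift of norm $R$. Where $\sigma>-\delta_0$, \eqref{rec} gives
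\begin{equation}\label{keq}
(\underline L+2DH_2+D^2L)\bk=0,\qquad 2DV_{1j}\bk=(D^2-1)V_{2j}\bk,\qquad V_{jk}\bk=0\qquad(j,k\ge3),
\end{equation}
and
\begin{equation}\label{Vk}
2Vk_n=(n+1)k_{n+1}+(n-1)k_{n-1}+iv(k_{n+2}+k_n).
\end{equation}

For small $\delta\le\delta_0/3$ we use $s=\sigma/\delta$ as the time coordinate. Let $G_{\lambda,\omega}(s)=\sqrt{\lambda/\pi}\,e^{i\omega s-\lambda s^2}$, where $\lambda$ is now any large real number. The standard bound for Hermite functions gives
\begin{equation}\label{herm}
|\p_s^lG_{\lambda',\omega'}|\le(5\lambda)^l\sqrt\lambda\,e^{-\lambda s^2/2}\qquad\text{for }\lambda\le\lambda'\le2\lambda,\quad |\omega'|\le2\lambda,\quad l\le2\lambda .
\end{equation}
For $|\omega|\le\lambda$ we put
\[
\bK=\big((15\lambda)^{-l}\p_s^lG_{\lambda,\omega}*\bk\big)_{0\le l\le\lambda},\qquad \Omega=\{|s|<1,\ 0<v<\lambda/R\},
\]
again with the $\ell^2$ norm. In $\Omega$, up to errors whose $L^2$ norms are bounded uniformly in $\lambda$, the function $\bK$ satisfies \eqref{keq} and
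\begin{equation}\label{bern}
|D\bK|\le R|\bK|,\qquad |\p_s\bK|\le15\lambda|\bK|,\qquad |V\bK|\le C(1+v)|\bK| .
\end{equation}
Indeed, the region $s\le-3$ contributes $O(\lambda^Ce^{Rv-2\lambda})$, and the derivative of the last component of $\bK$ is $O(\lambda^C3^{-\lambda}e^{Rv})$. For the third inequality we use \eqref{Vk} when $n\le2R(1+v)$, and \eqref{type} otherwise.

\subsection{The estimate}
Let $\Phi(s,v)$ be real and smooth, and let $\zeta(s,v)\in C_0^\infty(\Omega)$ take values in $[0,1]$. Both depend on $\lambda$, and the derivatives of $\zeta$ are polynomially bounded in $\lambda$. The second derivative of $\Phi$ in the direction of its level curves is
\[
Q_\Phi=\Phi_{ss}-2\Phi_{sv}\frac{\Phi_s}{\Phi_v}+\Phi_{vv}\frac{\Phi_s^2}{\Phi_v^2}.
\]
We assume that there are positive smooth functions $\mu,\ell_1,\ell_2,m$ of $(s,v)$ such that, on $\supp\zeta$:
\begin{itemize}
\item[(H1)] $|\p_s^j\p_v^k\Phi|\le C_1\mu\ell_1^{-j}\ell_2^{-k}$ for $1\le j+k\le6$, and $|\Phi_v|\ge\mu/(C_1\ell_2)$;
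\item[(H2)] $\mu\ge\mu_0\ge1$, \ $\ell_1\le C_1$, \ $\mu+v\le C_1\ell_2$, \ $\ell_2\le C_1\lambda\ell_1$, \ and $\lambda\mu\ell_1\le C_1\ell_2^2$;
\item[(H3)] $|\Phi_{vv}|\Phi_v^2\le m^2\le C_1\mu^3\ell_2^{-4}$, and the $v$-derivatives of $\log m$ and $\log(\mu^{3/2}\ell_2^{-2})$ have modulus at most $1/10$;
\item[(H4)] $Q_\Phi\ge C_0m^2\big(\lambda^2+\Phi_s^2+\Phi_s^2/\Phi_v^2\big)+\mu/(C_1\ell_1^2)$.
\end{itemize}
Here $C_0$ is a sufficiently large absolute constant. The function $\mu$ measures the strength of the weight, and $\ell_1,\ell_2$ are its length scales in $s$ and $v$.

\begin{lem}\label{car}
If $\delta$ and $1/\mu_0$ are small enough in terms of $C_1$, then for large $\lambda$
\[
\big\|\zeta e^\Phi|\bK|_1\big\|\le\lambda^CE,\qquad\text{where}\quad E=\sup_{\supp\zeta}e^\Phi+\big\|e^\Phi|\bK|_1\big\|_{L^2(\supp d\zeta)} .
\]
\end{lem}

\begin{proof}
Put $X_0=\delta\underline L/2$, $X_1=\delta H_2$, $X_2=\delta L/2$ and $b_j=X_js$. Then $X_0+X_2=\p_s$, $b_0=1-b_2$ and $X_jb_k=O(\delta)$. By \eqref{null}, the functions $b_1,b_2$ tend to zero with $\delta$ on the projection of $\supp\bk\cap\{s\ge-3\}$ to $\mathcal B$. Off this projection, $\bK$ is exponentially small in $\Omega$. Multiplying $\zeta$ by a cutoff in $F$, we may thus assume that $b_1,b_2=o(1)$ on $\supp\zeta$.

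Let $u=\zeta e^\Phi\bK$, $\xi_j=-iX_j$, $A=\sum D^j\xi_j$ and $A'=\xi_1+2D\xi_2$. Conjugation by $e^\Phi$ turns $D$, $\xi_j$ and $A$ into
\begin{equation}\label{P}
\begin{gathered}
\Theta=D+i\Phi_v,\qquad \Xi_j=\xi_j+ib_j\Phi_s,\\
\cP=\sum_j\Theta^j\Xi_j=A+i\Phi_vA'+(\Phi_{vv}-\Phi_v^2)\xi_2+i\sum_j\Theta^jb_j\Phi_s .
\end{gathered}
\end{equation}
The adjoints are obtained by changing the sign of $\Phi$, and $\|\cP u\|\le\lambda^CE$. Put
\[
\cN_0=\|\mu^{1/2}\ell_1^{-1}u\|,\qquad \cN_1=\|\mu^{1/2}\ell_2^{-1}A'u\|,\qquad \cN_2=\|\mu^{3/2}\ell_2^{-2}\xi_2u\|,
\]
and $\cN=\cN_0+\cN_1+\cN_2+\|\cP^*u\|$. Let $\eta$ denote any quantity that tends to zero with $\delta$ and $1/\mu_0$. We call a norm \emph{negligible} if it is at most $\eta\cN+\lambda^CE$, and a quadratic expression negligible if its modulus is at most $\eta\cN^2+\lambda^CE(E+\cN)$. By \eqref{bern}, we have $|D^ju|\le C|u|$ and $|\p_su|\le(15\lambda+|\Phi_s|)|u|$, up to errors of norm $\lambda^CE$.

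\smallskip\noindent\emph{Step 1: the commutator.}
The basic commutators are
\[
[\Theta^*,\Theta]=2\Phi_{vv},\qquad [\Theta^*,\Xi_j]=[\Xi_j^*,\Theta]=2b_j\Phi_{sv},\qquad [\Xi_j^*,\Xi_k]=(X_jX_k+X_kX_j)\Phi-[X_j,X_k].
\]
In $\cP^*\cP=\sum\Theta^{*j}\Xi_j^*\Xi_k\Theta^k$, exchange $\Xi_j^*$ and $\Xi_k$ and set aside the terms with $[X_j,X_k]$. In the other terms, move the starred factors to the right. Leibniz's rule gives
\begin{equation}\label{wick}
\|\cP u\|^2=\|\cP^*u\|^2-\sum_{j,k}([X_j,X_k]\Theta^ku,\Theta^ju)+\sum_{\alpha,\beta\ne0}\big(f_{\alpha\beta}\cP^{(\beta)*}u,\cP^{(\alpha)*}u\big).
\end{equation}
Here $\cP^{(\alpha)}$ is a derivative of the polynomial $\cP$ in the variables $(\Theta,\Xi)$. It is thus a multiple of $\Xi_1+2\Theta\Xi_2$, of $\Xi_2$, or of a power of $\Theta$. The function $f_{\alpha\beta}$ is a sum of products of at most $\min(|\alpha|,|\beta|)$ derivatives of $\Phi$. Each product carries one $\p_v$ for every differentiation in $\Theta$, and one $X_j$ for every differentiation in $\Xi_j$.

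Let $\ell^\alpha$ be the corresponding product of factors $\ell_2$ and $\ell_1$. By (H1) and (H2),
\[
|f_{\alpha\beta}|\le C\mu^{\min(|\alpha|,|\beta|)}\ell^{-\alpha}\ell^{-\beta},\qquad \|\mu^{|\alpha|-1/2}\ell^{-\alpha}\cP^{(\alpha)*}u\|\le C\cN+\lambda^CE .
\]
Terms with $\max(|\alpha|,|\beta|)\ge2$ therefore gain a factor $1/\mu_0$ and are negligible. Since $b_1,b_2=o(1)$, the terms with $|\alpha|=|\beta|=1$ add up, with negligible error, to
\begin{equation}\label{main}
2\int\Big(\Phi_{vv}|u'|^2+2\Phi_{sv}\re\langle u',u\rangle+\Phi_{ss}|u|^2\Big),\qquad u'=A'u-2i\Phi_v\xi_2u .
\end{equation}

\smallskip\noindent\emph{Step 2: the curvature term.}
The sum over $j,k$ in \eqref{wick} equals $\frac12\delta^2\re([H_1,H_2]2\Theta u,(\Theta^2-1)u)$. We show that it is negligible. Terms in which $D$ falls on $\zeta$ are bounded by $\lambda^CE^2$, after integrating one of $H_1,H_2$ by parts. Terms in which some $V_{jk}$ falls on $\zeta e^\Phi$ or on $r_{jk}$ are negligible, since $\delta^2|V_{jk}\Phi|\le C\delta\mu/\ell_1$. With $\Lambda=\zeta^2e^{2\Phi}$, $g_1=2D\bK$ and $g_2=(D^2-1)\bK$, we are left with
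\[
\delta^2\re\int\Lambda\, r_{jk}\langle V_{jk}g_1,g_2\rangle .
\]
For $j\ge3$, \eqref{keq} gives $V_{1j}g_1=V_{2j}g_2$. So the term with $V_{1j}$ contains the derivative $\frac12V_{2j}|g_2|^2$. After an integration by parts, the term with $V_{2j}$ contains $-\frac12V_{1j}|g_1|^2$. Both are negligible by a further integration by parts.

The term with $V$ reduces to the left side of the identity
\[
2\re(\Lambda r_{12}Vg,Dg)=-i(\Lambda_vr_{12}Vg,g)-(V(\Lambda r_{12})Dg,g)
\]
for $g=\bK$ and $g=D\bK$. After multiplication by $\delta^2$, the right side is negligible, by \eqref{bern} and $(1+v)|\Phi_v|\le C\mu$.

\smallskip\noindent\emph{Step 3: the skew part of $\cP$.}
By \eqref{P}, $(\cP-\cP^*)/2i=\Phi_vA'+\Phi_s-i\Phi_{vv}\xi_2$, up to terms containing $b_1$ or $b_2$. Multiplying by $\mu^{-1/2}$ and using (H1), we see that
\begin{equation}\label{Ap}
\big\|\mu^{1/2}\ell_2^{-1}\big(A'u+(\Phi_s/\Phi_v)u\big)\big\|\quad\text{is negligible.}
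\end{equation}
We may therefore replace $A'u$ by $-(\Phi_s/\Phi_v)u$ in \eqref{main}. The mixed terms with $\xi_2u$ are then multiples of $\Phi_{vv}\Phi_s\,X_2|u|^2$ and $\Phi_{sv}\Phi_v\,X_2|u|^2$. They are negligible by integration by parts, because $X_2s=b_2=o(1)$. With (H3), we conclude that, up to a negligible error,
\begin{equation}\label{pos}
\|\cP^*u\|^2+2\int Q_\Phi|u|^2\le8\|m\xi_2u\|^2 .
\end{equation}

\smallskip\noindent\emph{Step 4: the symmetric part of $\cP$.}
Since $X_0+X_2=\p_s$, we have, up to terms containing $b_1$ or $b_2$,
\[
(1+D^2+\Phi_v^2)\xi_2=-i\p_s+DA'-\tfrac12(\cP+\cP^*).
\]
Apply this to $u$, pair with $m^2\xi_2u$, and integrate by parts in $v$. Using (H3) and then \eqref{Ap}, we obtain, with absolute constants and up to negligible errors,
\[
\|m\xi_2u\|\le C\big(\|m\p_su\|+\|mA'u\|\big)\le C\big\|m(\lambda+|\Phi_s|+|\Phi_s/\Phi_v|)u\big\| .
\]
By (H4) and \eqref{pos}, $\|\cP^*u\|^2+\cN_0^2$ is negligible. The same estimate with $\mu^{3/2}\ell_2^{-2}$ in place of $m$, together with (H2) and \eqref{Ap}, bounds $\cN_1+\cN_2$ by $C\cN_0$ and a negligible error. Hence $\cN^2$ is negligible, and $\cN\le\lambda^CE$.

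This controls $\bK$, $X_2\bK$ and $A'\bK$ with the weight $\zeta e^\Phi$. As $D$ acts boundedly, it also controls $X_1\bK$. Finally, $\p_s\bK$ is controlled by \eqref{bern}.
\end{proof}

\section{Proof of Proposition \ref{uc}}

We apply Lemma \ref{car} with two weights. The first lowers the exponential growth rate of $\bk$ on the real axis. The second turns a small exponential rate into polynomial growth. Throughout, $r=v/\lambda$.

\subsection{Lowering the exponential rate}
Call $\rho>0$ \emph{admissible} if, for some $B>0$,
\begin{equation}\label{adm}
\limsup_{\delta\to0}\ \limsup_{\lambda\to\infty}\ \lambda^{-1}\log\big\|e^{-\rho v}|G_{\lambda,0}*\bk|_1\big\|_{L^2(s>-B,\ 0<r<B)}\le0 .
\end{equation}
By \eqref{type}, $R$ is admissible. Replacing $(\delta,\lambda)$ by $(b\delta,b^2\lambda)$ with $b>1$ leaves the convolution unchanged and enlarges the domain. So if \eqref{adm} holds for one $B$, it holds for all $B$.

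\begin{lem}\label{tail}
Let $\rho$ be admissible and let $\eps>0$. For all small $\delta$, all large $\lambda$ and $|\omega|\le\lambda$,
\[
\big\|e^{-\rho v+\lambda s_+^2/4}|\bK|_1\big\|_{L^2(\Omega)}\le e^{\eps\lambda},\qquad s_+=\max(s,0).
\]
\end{lem}

\begin{proof}
For $B\ge2$, the Fourier transform shows that
\[
G_{\lambda,\omega}=e^{\omega^2/(4(B-1)\lambda)}\,G_{\lambda',\omega'}*G_{B\lambda,0},\qquad (\lambda',\omega')=\tfrac B{B-1}(\lambda,\omega).
\]
Split $G_{B\lambda,0}*\bk$ into its parts in $s\le-B$, in $-B<s<\eps$ and in $s\ge\eps$, and use \eqref{herm}. Take $B$ large in terms of $\eps$. By \eqref{type}, the first part contributes $O(1)$ because it is far from $\Omega$, and the third does so because $\bk=0$ for $s>0$. The middle part is estimated by \eqref{adm}, since $s_+^2\le(s-s')^2+2\eps$ for $s'<\eps$ and $s\le1$. This gives the bound $e^{C\eps\lambda}$ with an absolute constant $C$.
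\end{proof}

Let $\zeta_0$ be a cutoff in $\Omega$ that equals $1$ on $\{|s|\le\frac12,\ 1\le v\le\lambda/2R\}$.

\begin{lem}\label{small}
Every $\rho>0$ is admissible.
\end{lem}

\begin{proof}
Let $\rho\le R$ be admissible. For small $\kappa$ and $\eps$ put
\[
\Phi=\lambda\big(-\rho r+\kappa(r+\eps)(s^2+2s)+\kappa^2r(1-40R^2r^2)\big).
\]
In $\Omega$, with constants independent of $\eps$,
\[
\Phi_v=-\rho+O(\kappa),\quad \Phi_s=O(\kappa\lambda(r+\eps)),\quad \Phi_{vv}=O(\kappa^2r/\lambda),\quad Q_\Phi=\lambda(r+\eps)(2\kappa+O(\kappa^2)).
\]
Take $\mu=\ell_2=\lambda$, $\ell_1=1$ and $m^2=C\kappa^2(r+\eps)/\lambda$. If $\kappa$ is small, then (H1)--(H4) hold for large $\lambda$, with $C_1$ depending on $\eps$. The number $\kappa$ is independent of $\eps$, and it can be chosen uniformly for $\rho$ bounded away from zero.

We claim that $\Phi/\lambda+\rho r-s_+^2/4\le4\eps$ on $\supp d\zeta_0$. This is clear where $v\le1$, and also where $s\ge\frac12$ because $\kappa$ is small. Where $s\le-\frac12$ it follows from $s^2+2s\le-\frac34$. Where $r\ge1/2R$ it follows from $1-40R^2r^2\le-9$ and $3\kappa rs_+-s_+^2/4\le9\kappa^2r$. Moreover $\Phi\le\eps\lambda$ in $\Omega$. Lemmas \ref{car} and \ref{tail} now give $\|\zeta_0e^\Phi|\bK|_1\|\le e^{6\eps\lambda}$ for small $\delta$ and large $\lambda$.

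For $-\kappa/8\le s\le\frac12$ and $r\le1/13R$ we have $\Phi\ge-(\rho-\kappa^2/2)v-\eps\lambda$. In the same range of $r$, the parts of $G_{\lambda,0}*\bk$ where $s\ge\frac12$ or $v\le1$ are bounded, by \eqref{type}. As $\eps$ is arbitrary, $\rho-\kappa^2/2$ is admissible. By the uniformity of $\kappa$, the infimum of the admissible numbers is zero.
\end{proof}

\subsection{Polynomial growth}
Put $\mathcal M(s_1,v_1)=\||\bk|_1\|_{L^2(s>s_1,\ 0<v<v_1)}$.

\begin{lem}\label{poly}
For all small $\delta$, we have $\mathcal M(-\frac1{16},v_1)\le Cv_1^C$ for $v_1\ge1$.
\end{lem}

\begin{proof}
Let $s_0\in[-\frac14,0]$ and $y=s-s_0$. Define $p(s,r)>\max(0,-y)$ in $\Omega$ by
\[
r=p(y+p)(y+3p),
\]
and put
\[
\Phi=-\mu_0\log p-\kappa\lambda p^7,\qquad \mu=\mu_0+7\kappa\lambda p^7,\qquad \ell_1=y+2p,\qquad \ell_2=\lambda p\ell_1^2 .
\]
We have $p\le\ell_1\le C$ and $v\le\ell_2$. As a function of $(y,p)$, $r$ satisfies
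\[
\p_pr=\ell_1^2+4p\ell_1-3p^2\in[\ell_1^2,3\ell_1^2],\qquad \p_yr=2p\ell_1,\qquad \p_y^2r=2p .
\]
Thus $\ell_1\p_s$ and $\ell_2\p_v$ are combinations of $p\p_p$ and $\ell_1\p_y$ whose coefficients are smooth functions of $p/\ell_1\in[0,1]$. This gives (H1), with a constant independent of $\kappa$, $\mu_0$ and $s_0$. The level curves $v(s)$ of $\Phi$ satisfy $v''=2\lambda p$. Differentiating $\Phi$ twice along them, we find
\[
Q_\Phi=-2\lambda p\,\Phi_v=\frac{2\mu}{\p_pr}\ge\frac{2\mu}{3\ell_1^2}.
\]

Let $\zeta$ be the product of $\zeta_0$ and a cutoff that vanishes for $p\le\lambda^{-1/6}$ and equals $1$ for $p\ge2\lambda^{-1/6}$. On its support,
\[
\frac{\lambda\mu\ell_1}{\ell_2^2}\le\frac\mu{\lambda p^5}\le\mu_0\lambda^{-1/6}+C\kappa .
\]
Take $m^2=C\mu^3\ell_2^{-4}$. Then $m^2\lambda^2=C\mu\ell_1^{-2}(\lambda\mu\ell_1/\ell_2^2)^2$, so (H2)--(H4) hold for small $\kappa$ and large $\lambda$. We fix $\kappa$, and then $\mu_0$ as required by Lemma \ref{car}.

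We now estimate $E$. On $\supp\zeta$ we have $e^\Phi\le\lambda^{\mu_0/6}$. Where $s\le-\frac12$ or $r\ge1/2R$, we have $p\ge c_0>0$ and $e^\Phi\le Ce^{-\kappa c_0^7\lambda}$. By Lemma \ref{small}, we can use Lemma \ref{tail} with $\rho+\eps<\min(\kappa c_0^7,\frac1{16})$. For small $\delta$, these regions and the region $s\ge\frac12$ then contribute $O(1)$. The region $v\le1$ contributes $O(\lambda^C)$.

Where $p\le2\lambda^{-1/6}$, we have $y\ge-2\lambda^{-1/6}$ and $v\le C\lambda^{5/6}$. Put $\nu=\lambda^{-1/200}$. By \eqref{herm} and \eqref{type}, the values of $\bk$ at $s\le s_0-\nu$ contribute $O(\exp(C\lambda^{5/6}-\lambda\nu^2/16))$ to $\bK$ there. Hence both $E$ and the norm of $|\bK|_1$ on this last region are bounded by
\begin{equation}\label{rhs}
\lambda^C\big(1+\mathcal M(s_0-\nu,C\lambda^{5/6})\big).
\end{equation}

On the set $\{s_0+\nu\le s\le0,\ v\le\lambda^{0.84}\}$ we have $p\le r/y^2\le\lambda^{-0.15}$, and so $\Phi\ge-\kappa$. By Lemma \ref{car}, the norm of $|G_{\lambda,\omega}*\bk|_1$ on this set is bounded by \eqref{rhs} for every $|\omega|\le\lambda$. The Fourier transform of $(4\pi\lambda)^{-1/2}\int_{-\lambda}^\lambda G_{\lambda,\omega}\,d\omega$ takes values in $[0,1]$ and equals $1+O(e^{-\lambda/16})$ on $[-\lambda/2,\lambda/2]$. By the decay of $\hat\varphi$, convolution with this kernel changes $\bk$ by $O(\exp(Rv-\lambda^{0.9}))$, which is bounded for $v\le\lambda^{0.84}$. So $\mathcal M(s_0+\nu,\lambda^{0.84})$ is bounded by \eqref{rhs} as well.

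With $v_1=\lambda^{0.84}$, it follows that for some $v_*$,
\[
\mathcal M(s_1,v_1)\le v_1^C\Big(1+\mathcal M\big(s_1-2v_1^{-1/200},\,v_1^{0.995}\big)\Big),\qquad -\tfrac18\le s_1\le-\tfrac1{16},\quad v_1\ge v_* .
\]
We iterate this from $s_1=-\frac1{16}$ until the second argument falls below $v_*$. If $v_*$ is large, the total shift in $s$ is less than $\frac1{16}$. The exponents of $v_1$ form a convergent geometric series, and the lemma follows.
\end{proof}

\subsection{End of the proof}
Since $w$ is real, $k_1(-v)=\overline{k_1(v)}$ for real $v$. By Lemma \ref{poly}, $k_1$ is therefore tempered in $v$ on the layer $s>-\frac1{16}$. By \eqref{type} and the Paley--Wiener--Schwartz theorem, its Fourier transform $\hat k_1(\vartheta)$ is a distribution supported in $|\vartheta|\le R$. By \eqref{keq}, it solves
\[
(X_0+\vartheta X_1+\vartheta^2X_2)\hat k_1=0 .
\]
Its support is thus invariant under the flow of this real vector field. For small $\delta$, the function $s$ increases strictly along the flow on the support. But if the support were nonempty, $s$ would attain a maximum on it. So $k_1=0$ on the layer.

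Put $\tilde w=\varphi*\varphi*w$. At $v=0$ we get $V\tilde w=0$ on the layer. The relation $LW_1+2H_2W_0=0$ then gives $H_2\tilde w=0$, and \eqref{comm} gives $H_1\tilde w=0$. As $H_1\sigma=-1$ on $\mathcal K$, the same flow argument shows that $\tilde w=0$ on the layer.

By Titchmarsh's convolution theorem \cite[Section 4.3]{Ho}, convolution with $\varphi$ does not change the upper endpoint of the support of $w(\cdot,F)$. Hence $w=0$ for $s>-\frac1{16}$, and $\mathcal K$ is empty. \qed

\section{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}

By Proposition \ref{red}, it is enough to prove Theorem \ref{t3}. We may assume that $q$ is real. Embed $M$ in a closed connected manifold $(N,g)$ of the same dimension, and extend $q$ by zero. Define
\[
w(t,x,\theta)=-\int_0^{\tau_+(x,\theta)}q(t+s,\gamma_{x,\theta}(s))\,ds\quad\text{for }x\in\operatorname{int}M,\qquad w=0\quad\text{elsewhere}.
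\]
This function is bounded. Almost every geodesic of $N$ meets $\p M$ only transversally, and by \eqref{lrt}, $w$ has no jump at the points of entry. Hence \eqref{tr} holds. After convolution in time with an arbitrary test function, the standing assumptions of Section 3 are satisfied. It suffices to prove that $w=0$.

Suppose that the projection $S$ of $\supp w$ to $\R\times N$ is nonempty. It is closed, and $t$ is bounded above on it. It does not meet $\R\times B(y_0,r_0)$ for some ball outside $M$, with $r_0$ less than the injectivity radius.

\subsection{The case $d\ge3$}
Let $\kappa>0$ bound the Hessians of all distance functions of $N$ at distance $r_0/2$. Fix $A>8\kappa$ and put $\Lambda(r)=r-e^{-Ar}/A$, so that $1<\Lambda'\le2$. The function $t-\Lambda(\dist(x,y_0))$ attains its maximum $c$ on $S$ at a point $(t_1,x_1)$.

We use Calabi's upper barrier for the distance. Let $y_1$ lie on a minimizing geodesic from $y_0$ to $x_1$, at distance $r_0/2$ from $x_1$, and put
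\[
f(x)=c+\Lambda\big(\dist(y_0,y_1)+\dist(y_1,x)\big).
\]
Then $S\subset\{t\le f\}$, $t_1=f(x_1)$, and $f$ is smooth near $x_1$. Let $r=\dist(x_1,y_0)$. If $\theta\in S_{x_1}N$ and $df(\theta)=1$, then
\[
\nabla^2f(\theta,\theta)\le\frac{\Lambda''}{\Lambda'^2}+\kappa\Lambda'\Big(1-\frac1{\Lambda'^2}\Big)\le e^{-Ar}\Big(2\kappa-\frac A4\Big)<0 .
\]
So every light ray tangent to $\{t=f\}$ at $(t_1,x_1)$ leaves $S$ immediately in both directions.

Since $|df(x_1)|>1$ and $d\ge3$, there is a frame $F_1$ at $x_1$ with $df(e_1)=1$ and $df(e_2)=0$. Proposition \ref{an} applies to a short segment of the ray in the direction $e_1$, with $J=\cos(\sqrt{K+1}\,(t-t_1))$. Proposition \ref{uc} then applies near $F_1$ with
\[
\sigma=t-f(x)-\dist(F,F_1)^2,
\]
for which $\mathcal K\subset\{(t_1,F_1)\}$. Thus $w=0$ near $(t_1,x_1,e_1)$, and by \eqref{tr}, $q=0$ near $(t_1,x_1)$. Over this neighborhood, $\supp w$ is invariant under the flow of $\p_t+X$. Every light ray through $(t_1,x_1)$ enters $\{t>f\}$ arbitrarily close to that point. Hence $(t_1,x_1)\notin S$, a contradiction.

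\subsection{The case $d=2$}
Let $t-\dist(x,y_0)$ attain its maximum $c$ on $S$ at $(t_1,x_1)$. Let $\gamma$ be a unit speed geodesic with $\gamma(0)=y_0$ that minimizes up to $x_1$. Put
\[
y_1=\gamma(r_0/2),\qquad f(x)=c+r_0/2+\dist(y_1,x).
\]
Then $S\subset\{t\le f\}$. By the case of equality in the triangle inequality, each point of $S\cap\{t=f\}$ has the form $(c+r,\gamma(r))$, where $r\ge r_0$ and $\gamma$ minimizes on $[0,r]$. Let $r_1$ be the largest such $r$.

Since $y_1$ is an interior point of $\gamma|_{[0,r_1]}$, the point $\gamma(r_1)$ is not a cut point of $y_1$. So for some $\eps>0$, the function $f$ is smooth near $\gamma([3r_0/4,r_1+\eps])$, and this segment has no point conjugate to $y_1$. The corresponding light ray has both ends outside $S$. The scalar Jacobi equation has a positive solution on the segment. Solving it with $K$ slightly increased gives a function $J$ that satisfies \eqref{jac}.

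Proposition \ref{an} therefore applies to this ray, and Proposition \ref{uc} applies near it with
\[
\sigma=t-f(x)-|e_1-\nabla f|^2 .
\]
Condition \eqref{null} holds because $e_1=\nabla f$ on $\mathcal K$. Thus $w=0$ near $(t_1,x_1,\nabla f(x_1))$, and $q=0$ near $(t_1,x_1)$. Light rays through $(t_1,x_1)$ in all other directions enter $\{t>f\}$ immediately. As before, $(t_1,x_1)\notin S$. This contradiction completes the proof. \qed

\end{document}
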